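# Existence, stability and nonnegativity of weak kinetic shocks for long-range interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boltzmann equation without angular cutoff, for every inverse power law, and the Landau equation with Coulomb interaction. We prove that every sufficiently weak Lax shock has a kinetic profile, that this profile is nonnegative, and that it is asymptotically stable up to a time-dependent shift. The perturbations live on $\mathbb R\times\mathbb T^2$. They need not have zero mass, and their admissible size does not depend on the shock strength.

## 1. Introduction

We study
$$\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad x=(x_1,x')\in\Omega=\mathbb R\times\mathbb T^2,\quad v\in\mathbb R^3,$$
with $|\mathbb T^2|=1$, for two collision operators.

**(B)** The Boltzmann operator $Q(G,F)=\iint B\,(G_*'F'-G_*F)\,d\sigma\,dv_*$ with $B=|v-v_*|^\gamma b(\cos\vartheta)$. Here $b$ is supported in $\vartheta\le\pi/2$. On that range $\vartheta^{2+2s}b$ lies between two positive constants and has a limit at $0$. We assume
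$$0<s<1,\qquad \max\{-3,-\tfrac32-2s\}<\gamma\le1 .$$
This covers all potentials $|x|^{-(p-1)}$ with $p>2$, for which $s=1/(p-1)$ and $\gamma=1-4s$.

**(L)** The Landau operator $Q(G,F)=\nabla_v\cdot\int\Phi(v-v_*)(G_*\nabla F-F\nabla G_*)\,dv_*$ with $\Phi(z)=|z|^{-1}(I-z\otimes z/|z|^2)$.

A *shock profile* is a travelling wave joining two Maxwellians that satisfy the Rankine–Hugoniot and Lax conditions.

### Previous results

With angular cutoff, weak profiles were constructed by Nicolaenko–Thurber [NT] and Métivier–Zumbrun [MZ] for hard spheres, by Caflisch–Nicolaenko [CN] for hard potentials, and by Duan–Li–Zhang [DLZ] for $-3<\gamma\le1$. Liu–Yu [LY] proved stability under zero-mass perturbations for hard spheres and deduced positivity. Later stability results, also with cutoff, include Yu [Yu], Deng–Xu [DX] and Wang–Yu [WY].

For long-range interactions, to my knowledge, only existence and local uniqueness were known, and only in two cases. Albritton–Bedrossian–Novack [ABN] treated (L). Wynter [Wy] treated (B) with $0<\gamma<1$ and $s<1/2$, which for inverse power laws means $p>5$. Wynter notes that neither family is known to be nonnegative. Stability of Landau shocks is listed as open in [DYY].

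### Notation

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $c=\sqrt{5/3}$. In the frame moving with speed $c$, write $F=\mu+\sqrt\mu f$. Then
$$(\partial_t+\mathcal T+L)f=\Gamma(f,f),\qquad \mathcal T=\sum_jA_j\partial_{j},\quad (A_1,A_2,A_3)=(v_1-c,v_2,v_3).\tag{1}$$
Here $\Gamma$ is the symmetrization of $\Gamma_0(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$, and $L=-2\Gamma(\sqrt\mu,\cdot)$. Put $A=A_1$. Let $P$ be the orthogonal projection onto $\mathcal N=\operatorname{span}\{1,v_j,|v|^2\}\sqrt\mu$, and let $P^\perp=I-P$.

The space $N$ is the completion of the Schwartz class in the norm
$$|f|_N^2=\iiint B\big[\mu_*(f'-f)^2+f_*^2(\sqrt{\mu'}-\sqrt\mu)^2\big]\quad\text{in case (B)},$$
$$|f|_N^2=\int(\Phi*\mu)^{ij}(\partial_{v_i}f\,\partial_{v_j}f+v_iv_jf^2)\quad\text{in case (L)}.$$
Its dual is $N^*$. With $W=\langle v\rangle^\ell$, define $L^2_\ell$, $N_\ell$ and $N_\ell^*$ by
$$|f|_\ell=|Wf|_{L^2},\qquad |f|_{N_\ell}=|Wf|_N,\qquad |f|_{N^*_\ell}=|Wf|_{N^*}.$$
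Single bars and $\langle\cdot,\cdot\rangle$ refer to $v$ only. Double bars and $(\cdot,\cdot)$ include $L^2$ integration in $x$. We write $H^jY$ for $H^j_x(Y)$. Equations hold in the sense of distributions.

For small $U\in\mathcal N$, define $m(U)$ by requiring that $\mu+\sqrt\mu\,m(U)$ be a Maxwellian and that $Pm(U)=U$. The Euler fluxes are $\mathbb F_j(U)=PA_jm(U)$. The matrix $A_0=\mathbb F_1'(0)=PAP$ on $\mathcal N$ has eigenvalues $0,-c,-c,-c,-2c$. Its kernel is spanned by the unit vector
$$\varphi=\sqrt{3/10}\,\big(cv_1+|v|^2/3\big)\sqrt\mu .$$

By reflection, scaling and a Galilean transformation, every weak Lax shock can be given speed $c$ and end states $f_\pm=m(U_\pm)$ with
$$U_\pm=O(\varepsilon),\qquad \mathbb F_1(U_+)=\mathbb F_1(U_-),\qquad U_+-U_-=-\varepsilon\varphi+O(\varepsilon^2).\tag{2}$$
Here $\varepsilon=|U_+-U_-|$ is the shock strength, and the minus sign is the Lax condition.

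### The result

**Theorem.** *Assume (B) or (L), and fix integers $\ell\ge6$ and $k\ge4$. There are $\varepsilon_0,\delta_0,C>0$ such that the following holds for every shock (2) with $0<\varepsilon\le\varepsilon_0$.*

**(i) Existence.** *Equation (1) has a stationary solution*
$$\bar f(x_1)=f_-+\theta(x_1)(f_+-f_-)+r(x_1),\qquad \theta=(1+e^{-\lambda x_1})^{-1},\quad\lambda\approx\varepsilon,$$
*with*
$$\sum_{j\le k}\varepsilon^{1/2-j}\big\|\langle\varepsilon x_1\rangle^k\partial_1^jr\big\|_{N_{\ell+2}}\le C\varepsilon^2.\tag{3}$$

**(ii) Stability.** *If $\|f_{\rm in}-\bar f\|_{H^2L^2_\ell}\le\delta_0$, then (1) has a unique global solution with $f(0)=f_{\rm in}$ and*
$$f-\bar f\in C([0,\infty);H^2L^2_\ell)\cap L^2_{\rm loc}([0,\infty);H^2N_\ell).$$
*There is a $C^1$ shift $X(t)$ such that $g(t,x)=f(t,x_1+X(t),x')-\bar f(x_1)$ satisfies*
$$\sup_{t\ge0}\|g\|^2_{H^2L^2_\ell}+\int_0^\infty\big(\|\nabla_xg\|^2_{H^1N_\ell}+\varepsilon\dot X^2\big)dt\le C\|f_{\rm in}-\bar f\|^2_{H^2L^2_\ell},\tag{4}$$
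$$\sup_x|g(t,x)|_0+|\dot X(t)|\to0\qquad(t\to\infty).$$

**(iii) Nonnegativity.** *The profile satisfies $\mu+\sqrt\mu\bar f\ge0$. The solutions in (ii) satisfy $F\ge0$ whenever their data do.*

Parts (ii) and (iii) are new for every kernel considered. Part (i) is new for (B) when $\gamma\le0$ or $s\ge1/2$, and so for all $2<p\le5$. The theorem concerns weak shocks only. It gives no rate of convergence and does not assert that $X(t)$ has a limit.

### Method

For soft interactions $L$ has no spectral gap. We use the remedy that Strain [St] devised for time decay near a constant state. A weighted energy estimate is added to a large multiple of an unweighted one. The weight is placed on the microscopic part at low frequency and on the whole solution at high frequency. Every polynomial weight is then controlled without loss, and spare weights can be traded for decay.

Section 4 uses a stationary version of this idea, in which weights are traded for decay in $x_1$. Section 5 builds such a Lyapunov functional around the shock. One additional term, $E_4$ below, recovers two thirds of the acoustic viscosity from the kinetic dissipation. Any fraction above one half is enough to beat the compression in the shock layer.

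## 2. Collision estimates

**Lemma 1.** *The following hold for integer weights.*

**(a)** *For $\ell\ge0$ we have $N_{\ell+1}\subset N_\ell\cap L^2_\ell$ and $L^2_{\ell+1}\subset N_\ell^*\subset N^*$. Multiplication by $v_j$ maps $N_{\ell+2}$ to $N_\ell$.*

**(b)** *$L:N\to N^*$ is symmetric, $\langle Lf,f\rangle\approx|P^\perp f|_N^2$, and $P\Gamma=0$.*

**(c)** $|\Gamma_0(f,g)|_{N^*}\lesssim|f|_0|g|_N+|f|_N\min\{|g|_0,|g|_N\}$.

**(d)** *For $\ell\ge6$, $\ \langle Lf,W^2f\rangle\ge c_0|f|_{N_\ell}^2-C|f|_N^2$ with $c_0>0$.*

**(e)** *For $\ell\ge6$,*
$$|\Gamma(f,g)|_{N_\ell^*}\lesssim\min\big\{|f|_{N_\ell}|g|_{N_\ell},\ |f|_\ell|g|_{N_\ell}+|f|_{N_\ell}|g|_\ell\big\}.$$

**(f)** *If $H\in N_6$, its positive and negative parts satisfy $|H^\pm|_N\le|H|_N$ and $\langle\Gamma_0(H^+,H^+),H^-\rangle\ge0$.*

*Proof.* **Case (L).** Parts (a) and (b) follow from Guo's description of the norm and his coercivity estimate [Gu]. Part (d) is in [SG, Lemma 9]. Parts (c) and (e) follow from the bound
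$$|\Gamma_0(f,g)|_{N^*_\ell}\lesssim|f|_{-1}|g|_{N_\ell}\qquad(\ell\ge0)$$
of [SZ, Proposition 2.2].

**Case (B).** Part (b) is [AMUXY, Theorem 1.1]. Propositions 2.1 and 2.2 there give
$$-\langle\Gamma_0(\sqrt\mu,f),f\rangle\ge\tfrac12\langle Lf,f\rangle,\qquad |\langle v\rangle^{\gamma/2}f|_{H^s}+|f|_{s+\gamma/2}\lesssim|f|_N\lesssim|\langle v\rangle^{s+\gamma/2}f|_{H^s}.\tag{5}$$
This implies (a).

If $\gamma+2s<0$, part (c) follows from [AMUXY, Theorem 1.2], which gives
$$|\Gamma_0(f,g)|_{N^*}\lesssim |f|_{s+\gamma/2}|g|_N+(|f|_N+|f|_0)|g|_{s+\gamma/2}.$$
If $\gamma+2s\ge0$, it follows from $|\Gamma_0(f,g)|_{N^*}\lesssim|f|_0|g|_N$, which is [GS, Theorem 2.1]. The norms of these two papers are equivalent, since both are equivalent to $(\langle Lf,f\rangle+|Pf|^2)^{1/2}$.

For (d) and (e) we estimate the commutator
$$\mathcal C(f,g,h)=\langle W\Gamma_0(f,g)-\Gamma_0(f,Wg),h\rangle=\iiint Bf_*g\sqrt{\mu'_*}\,(W'-W)h'.$$
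We claim that
$$|\mathcal C|\lesssim\big(|f|_5|g|_{\ell+\gamma/2}+|f|_{\ell+\gamma/2}|g|_2+|f|_{\ell-2}|g|_{N_4}\big)|h|_N.\tag{6}$$

Put $\rho=|v-v_*|$ and $V=\langle v\rangle+\langle v_*\rangle$. Then $|W'-W|\lesssim\vartheta\rho V^{\ell-1}$. Write $h'=(h'-h)+h$, and split $\mathcal C=\mathcal C_1+\mathcal C_2$ accordingly. Since $\iiint B\mu_*'(h'-h)^2\le|h|_N^2$,
$$|\mathcal C_1|\lesssim|h|_N\Big(\iint\rho^{\gamma+2}V^{2\ell-2}f_*^2g^2\Big)^{1/2}.$$

For $\mathcal C_2$, Taylor's formula and symmetry about the axis $v-v_*$ give $|\int b\,(W'-W)d\sigma|\lesssim\rho V^{\ell-1}$. We also have
$$|\sqrt{\mu_*'}-\sqrt{\mu_*}|\lesssim(\vartheta\rho)^s\big(\mu_*^{1/4}+(\mu_*')^{1/4}\big),\qquad V\lesssim\langle v\rangle\min\{\langle v_*\rangle,\langle v_*'\rangle\}.$$
The second bound uses $\rho\le\sqrt2|v-v_*'|$. Since $\int b\,\vartheta^{1+s}d\sigma<\infty$,
$$|\mathcal C_2|\lesssim\iint(\rho^{\gamma+1}+\rho^{\gamma+1+s})\langle v\rangle^{\ell-1}|f_*gh|.$$

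On $\{\rho\ge1\}$ use $\rho^a\lesssim\langle v\rangle^a\langle v_*\rangle^{|a|}$, and the same bound with $v$ and $v_*$ exchanged. This gives the first two terms of (6).

On $\{\rho\le1\}$ we have $\langle v\rangle\approx\langle v_*\rangle$, $\rho^{\gamma+2}\le\rho^{-2s}$ and $\rho^{\gamma+1}\le\rho^{-s}\rho^{-s-1/2}$. The function $\rho^{-2s-1}$ is locally integrable. By Cauchy–Schwarz and the fractional Hardy inequality, both remaining contributions are bounded by a constant times
$$|h|_N\Big(\iint_{\rho\le1}\rho^{-2s}\langle v_*\rangle^{2\ell-4}f_*^2\,\langle v\rangle^4g^2\Big)^{1/2}\lesssim|h|_N|f|_{\ell-2}|\langle v\rangle^2g|_{H^s}.$$
With (5), this proves (6).

Part (e) follows from (6) and from (c) applied to $(f,Wg)$. Applying (5), (6) and (c) to the two terms of $L$ gives
$$\langle Lf,W^2f\rangle\ge\tfrac12\langle L(Wf),Wf\rangle-C\big(|f|_{\ell+\gamma/2}+|f|_5+|f|_{N_4}\big)|f|_{N_\ell}.$$
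By (5) and interpolation, the bracket is at most $\eta|f|_{N_\ell}+C_\eta|f|_N$ for any $\eta>0$. This proves (d).

**Part (f).** The norm bound is clear from the definition of $N$. Approximate $H$ by Schwartz functions, and $t^+$ by smooth functions $\chi$ with $0\le\chi'\le1$ that vanish for $t\le0$. By dominated convergence, $G_\pm=\chi(\pm H)$ approximate $H^\pm$ in $N\cap L^2$. Since $G_+G_-=0$, the form $\langle\Gamma_0(G_+,G_+),G_-\rangle$ is zero in case (L). In case (B) only its nonnegative gain term remains. Pass to the limit using (c). ∎

We also use Lions' form of the Lax–Milgram theorem [Li, Chapter III]. Let $\mathcal D$ be a normed space continuously embedded in a Hilbert space $\mathcal H$. Let $\mathfrak a$ be a bilinear form on $\mathcal H\times\mathcal D$, continuous in its first argument, with $\mathfrak a(\zeta,\zeta)\gtrsim\|\zeta\|_{\mathcal D}^2$. Then each $S\in\mathcal D^*$ equals $\mathfrak a(z,\cdot)$ for some $z$ with $\|z\|_{\mathcal H}\lesssim\|S\|$.

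## 3. The acoustic mode

By (b) and (d), the form $\langle(L+P)f,(K+W^2)f\rangle$ is coercive on $N_\ell$ for large $K$. Hence the unique solution $\psi\in N$ of $(L+P)\psi=A\varphi$ lies in every $N_\ell$. So does $A\psi$, by (a). Since $PA\varphi=0$,
$$L\psi=A\varphi,\qquad P\psi=0,\qquad \kappa:=\langle A\varphi,\psi\rangle=\langle L\psi,\psi\rangle>0.$$

The map $m$ is smooth with values in the Schwartz class, and
$$m(U)=U+\tfrac12P^\perp(U^2/\sqrt\mu)+O(|U|^3).$$
Expanding $Lm=\Gamma(m,m)$ to second order gives $\Gamma(\varphi,\varphi)=\frac12L(\varphi^2/\sqrt\mu)$. Therefore
$$\beta:=\langle\Gamma(\varphi,\varphi),\psi\rangle=\tfrac12\varphi\cdot\mathbb F_1''(0)(\varphi,\varphi)=\tfrac12\int\frac{A\varphi^3}{\sqrt\mu}\,dv=\frac{20c}9\Big(\frac3{10}\Big)^{3/2}>0.\tag{7}$$

## 4. Existence

In this section $x=x_1$. Put $\mathcal V=\mathcal N\oplus\mathbb R\psi$. As in [CN], we split off one scalar equation. The rest of the problem can be inverted with no loss of weight.

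**Lemma 2.** *Let $\ell\ge6$, and let $S\in H^k(\mathbb R;N_\ell^*)$ satisfy $S(x)\perp\mathcal V$. Then $Az'+Lz=S$ has a unique solution $z=\mathcal RS$ in $L^2(\mathbb R;N_\ell)$. It satisfies $Az\perp\mathcal V$ and $\|\partial^jz\|_{N_\ell}\lesssim\|\partial^jS\|_{N_\ell^*}$ for $j\le k$.*

*Proof.* We add a finite-rank damping term, as in [UYY]. Let $p_1,\dots,p_5$ be a basis of $\mathcal N$, let $p_6=\psi$, and set $\mathcal Mz=\sum_i\langle z,Ap_i\rangle Ap_i$.

If $z\in\mathcal N$ and $Az\perp\mathcal V$, then $z$ is a multiple of $\varphi$, and $\kappa>0$ forces $z=0$. Thus $L+\mathcal M$ is coercive on $N$. By (d), for large $K$,
$$\langle(L+\mathcal M)z,(K+W^2)z\rangle\gtrsim|z|^2_{N_\ell}.$$
The operator $A\partial_x$ is skew for this pairing. Lions' theorem, with Schwartz test functions, gives a solution of $Az'+(L+\mathcal M)z=S$ with $\|z\|_{N_\ell}\lesssim\|S\|_{N_\ell^*}$.

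Pair this equation with each $p_i$, and use $\langle Lz,\psi\rangle=\langle Az,\varphi\rangle$. The six functions $\langle Az,p_i\rangle$ then solve a homogeneous linear ODE with constant coefficients. They lie in $L^2(\mathbb R)$, so they vanish. Hence $\mathcal Mz=0$.

For uniqueness, suppose $(i\xi A+L)\hat z=0$. Pairing with $\hat z$ gives $P^\perp\hat z=0$. Then $\xi A\hat z=0$, so $z=0$. The derivative bounds follow by difference quotients. ∎

### The approximate profile

We use the Mott-Smith ansatz [MS]:
$$f^0=f_-+\theta d,\qquad d=f_+-f_-=-\varepsilon\varphi+O(\varepsilon^2),\qquad \theta'=\lambda\theta(1-\theta).$$
The expression $Lf^0-\Gamma(f^0,f^0)$ is quadratic in $\theta$ and vanishes at $\theta=0$ and $\theta=1$. The residual is therefore exactly
$$E=A(f^0)'+Lf^0-\Gamma(f^0,f^0)=\theta(1-\theta)\big(\lambda Ad+\Gamma(d,d)\big).$$
By (2), $PAd=0$. We obtain $E\perp\mathcal V$ by choosing
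$$\lambda=-\frac{\langle\Gamma(d,d),\psi\rangle}{\langle Ad,\psi\rangle}=\frac\beta\kappa\,\varepsilon+O(\varepsilon^2).\tag{8}$$

### The correction

We must solve $Ar'+Lr=G-E$, where $G=\Gamma(2f^0+r,r)$. Put $\Pi G=G-\kappa^{-1}\langle G,\psi\rangle A\varphi$, which is orthogonal to $\mathcal V$. It suffices to find $r=u\varphi+z$, with $u$ scalar, such that
$$\kappa u'=\langle G,\psi\rangle,\qquad z=\mathcal R(\Pi G-E).\tag{9}$$

Subtracting the equilibrium equations for $f_\pm$ gives
$$\langle\Gamma(f_++f_-,d),\psi\rangle=\langle Ld,\psi\rangle=\langle Ad,\varphi\rangle=0.$$
Hence $\langle\Gamma(f_++f_-,\varphi),\psi\rangle=O(\varepsilon^2)$. Since $2f^0=f_++f_-+(2\theta-1)d$, it follows that
$$2\langle\Gamma(f^0,\varphi),\psi\rangle=\kappa\lambda(1-2\theta)+O(\varepsilon^2),$$
where the error is affine in $\theta$. Write the first equation of (9) as $u'-\lambda(1-2\theta)u=Z(u,z)$. With $u(0)=0$ it becomes
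$$u(x)=\int_0^x\frac{\theta'(x)}{\theta'(y)}Z(y)\,dy.\tag{10}$$
On the range of integration, $\theta'(x)/\theta'(y)\le4e^{-\lambda|x-y|}$.

Use the norms $[r]_l^2=\sum_{j\le k}\varepsilon^{1-2j}\|\partial^jr\|_{N_l}^2$, and $[u]$ for scalars. These are $H^k$ norms in the variable $\varepsilon x$, so product estimates are uniform in $\varepsilon$. By the first bound in (e),
$$[Z]\lesssim\varepsilon^2[u]+\varepsilon[z]_l+[r]_l^2.$$
Let $\tilde u$ be the right side of (10), and let $\tilde z=\mathcal R(\Pi G-E)$. Young's inequality, the ODE for $\tilde u$, and Lemma 2 give
$$[\tilde u]\le C\big(\varepsilon[u]+[z]_l+\varepsilon^{-1}[r]_l^2\big),\qquad[\tilde z]_l\le C\big(\varepsilon^2+\varepsilon[r]_l+[r]_l^2\big).$$
The corresponding bounds hold for differences. Thus, for small $\varepsilon$, the map $(u,z)\mapsto(\tilde u,\tilde z)$ is a contraction of the ball $[u]+4C[z]_l\le8C^2\varepsilon^2$. We take $l=\ell+2+3k$.

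### Trading velocity weights for spatial decay

For $R\ge1$, let $\rho=\langle\varepsilon x\rangle/\langle\varepsilon x/R\rangle$. This function is bounded, $\rho\ge1$, and $|\partial^i\rho|\lesssim\varepsilon^i$ for $i\ge1$, uniformly in $R$. Since $Az\perp\mathcal V$, Lemma 2 gives
$$\rho^jz=\mathcal R\big(\rho^j(\Pi G-E)+(\rho^j)'Az\big).$$
By (a), $A$ maps $N_{l+3}$ to $N_l^*$. Also $\rho(x)/\rho(y)\lesssim\langle\varepsilon(x-y)\rangle$, which the kernel in (10) absorbs. Hence
$$[\rho^jz]_l\lesssim\varepsilon^2+\varepsilon[\rho^jr]_l+\varepsilon[\rho^{j-1}z]_{l+3},\qquad[\rho^ju]\lesssim\varepsilon[\rho^jr]_l+[\rho^jz]_l.$$
Absorb the terms $\varepsilon[\rho^jr]_l$ and induct on $j\le k$, lowering $l$ by three at each step. Letting $R\to\infty$ gives (3). This proves (i). ∎

## 5. Stability

### 5.1 Local solutions and the shift

Consider first $(\partial_t+\mathcal T+L)g=S$ on $[0,1]$, with data in $L^2_xL^2_\ell$ and $S\in L^2_{t,x}N_\ell^*$. Lions' theorem with the multiplier $e^{-Ct}(K+W^2)$ gives a solution in $L^2_{t,x}N_\ell$. It is unique, by mollification in $x$ and the unweighted energy estimate.

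For Schwartz data and sources, the solution has all weights and all $x$-derivatives. The energy identities with weights $1$ and $W^2$ are then valid. By density they hold in general, and $g\in C_tL^2_xL^2_\ell$.

By (e), (3) and the embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$,
$$\|\Gamma(\bar f,g)\|_{H^2N_\ell^*}\lesssim\varepsilon\|g\|_{H^2N_\ell},$$
$$\|\Gamma(g,\tilde g)\|_{H^2N_\ell^*}\lesssim\|g\|_{H^2L^2_\ell}\|\tilde g\|_{H^2N_\ell}+\|g\|_{H^2N_\ell}\|\tilde g\|_{H^2L^2_\ell}.$$
A contraction argument therefore solves (1) for unit time, for data within a fixed small distance of any translate of $\bar f$. The same estimates on short intervals give uniqueness.

Following Kang–Vasseur–Wang [KVW], define the shift by $X(0)=0$ and
$$\dot X=2\beta\tau,\qquad\tau=\int_\Omega\theta'(x_1)\langle g,\varphi\rangle\,dx,\qquad g=f(t,x_1+X,x')-\bar f .$$
The right side is Lipschitz in $X$, because $Pf$ is bounded and $\theta''\in L^1$. The perturbation solves
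$$(\partial_t+\mathcal T+L-\dot X\partial_1)g=\dot X\bar f'+\Gamma(2\bar f+g,g)=:S_0.\tag{11}$$

Assume that $\|g\|_{H^2L^2_\ell}\le\delta$ on $[0,T]$, and put $\nu=\varepsilon+\delta$. All constants below are independent of $\varepsilon$, $\delta$ and $T$.

### 5.2 Decomposition and error terms

Decompose around the local Maxwellians, as in [LYY]:
$$\bar f+g=m(U)+n,\qquad\bar f=m(\bar U)+\bar n,\qquad Pn=P\bar n=0.$$
Set
$$w=U-\bar U=Pg,\qquad h=n-\bar n,\qquad y=w+h,\qquad e=g-y=P^\perp\big(m(U)-m(\bar U)\big).$$
Write $w=w_\varphi\varphi+w^\perp$ with $w^\perp\perp\varphi$, and put $\|w\|_\theta^2=\varepsilon\int\theta'|w|^2dx$. Define
$$D=\|h\|_{N_\ell}^2+\|\nabla g\|_{H^1N_\ell}^2+\|w\|_\theta^2,\qquad D_1=\|P^\perp\nabla g\|_{H^1N}^2.$$
Since $\theta'dx$ is a probability measure, $|\dot X|\lesssim\delta$ and $\varepsilon\dot X^2\lesssim D$.

We control the profile by the two functions
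$$\omega_0=\varepsilon\theta'+\sum_{j\le3}|\partial_1^jr|_{N_{\ell+2}},\qquad\omega_1=\varepsilon^2\theta'+|r'|_N.$$
Since $f^0-m(Pf^0)=O(\varepsilon^2\theta(1-\theta))$, we have
$$|\bar n|_{N_\ell}+\sum_{j=1}^3|\partial_1^j\bar f|_{N_{\ell+2}}\lesssim\omega_0,\qquad|\bar U'+\varepsilon\theta'\varphi|+|\mathbb F_1'(\bar U)\bar U'|\lesssim\omega_1.\tag{12}$$
By (3), $\omega_0\lesssim\varepsilon^2$ and $\int\langle\varepsilon x_1\rangle\omega_i\,dx_1\lesssim\varepsilon^{1+i}$ for $i=0,1$.

For fixed $x'$ we have $|w(x_1)|^2\le2|w(\tilde x_1)|^2+2|x_1-\tilde x_1|\int|\partial_1w|^2$. Averaging against $\theta'(\tilde x_1)d\tilde x_1$ gives
$$|w(x_1)|^2\lesssim\int_{\mathbb R}\theta'|w|^2+\varepsilon^{-1}\langle\varepsilon x_1\rangle\int_{\mathbb R}|\partial_1w|^2.$$
It follows that
$$\int\omega_1|w|^2\lesssim\varepsilon D,\qquad\|\omega_0w\|+\|\dot X\omega_0\|\lesssim\varepsilon D^{1/2},\qquad|\dot X|\int\omega_1|w|\lesssim\varepsilon D.\tag{13}$$
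Thus polynomial decay of $r$ is enough. No pointwise comparison of $\bar f'$ with $\theta'$ is needed.

**Lemma 3.** *We have $\|\nabla e\|_{H^1N_l}\lesssim\nu D^{1/2}$ for each $l$. Moreover*
$$(\partial_t+\mathcal T+L-\dot X\partial_1)y=S_1,\qquad\|S_1\|_{N_\ell^*}+\|\nabla S_0\|_{H^1N_\ell^*}\lesssim\nu D^{1/2}.\tag{14}$$

*Proof.* Since $P^\perp m'(0)=0$, in every $N_l$ we have
$$|\partial_te|\lesssim\nu|\partial_tw|,\qquad|\nabla e|\lesssim\nu|\nabla w|+\omega_0|w|,$$
$$|\nabla^2e|\lesssim\nu|\nabla^2w|+|\nabla w|^2+\omega_0(|\nabla w|+|w|).$$
Applying $P$ to (11) gives $\|\partial_tw\|\lesssim D^{1/2}$. Also $\|\nabla w\|_{L^4}^2\lesssim\delta D^{1/2}$. With (13), all three derivatives of $e$ are $O(\nu D^{1/2})$ in $L^2_xN_l$. In particular,
$$\sup_x|h|_{N_\ell}\lesssim\|h\|_{H^2N_\ell}\lesssim D^{1/2},\qquad\sup_x|h|_\ell\lesssim\delta.\tag{15}$$

Using $Lm=\Gamma(m,m)$, we find
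$$S_1=2\Gamma(m(U)+\bar n,h)+\Gamma(h,h)+2\Gamma(w+e,\bar n)+\dot X\bar f'-(\partial_t+\mathcal T-\dot X\partial_1)e.$$
Estimate $\Gamma(h,h)$ by the second bound in (e) and (15). Estimate the other collision terms by the first bound in (e). Then (12) and (13) give the claim for $S_1$.

For $1\le|\alpha|\le2$, the terms of $\partial^\alpha S_0$ are of three kinds.

- The terms $\dot X\partial^\alpha\bar f'$, $\Gamma(\partial^\alpha\bar f,g)$, $\Gamma(\partial\bar f,\partial g)$ and $\Gamma(\bar f+w+e,\partial^\alpha g)$ are $O(\nu D^{1/2})$. This follows from (12), (13) and the first bound in (e).
- By the second bound in (e), $\Gamma(h,\partial^\alpha g)$ is bounded by $\sup|h|_\ell\|\partial^\alpha g\|_{N_\ell}+\sup|h|_{N_\ell}\|\partial^\alpha g\|_\ell\lesssim\delta D^{1/2}$.
- By the same bound and $H^1\subset L^4$, $\Gamma(\partial g,\partial g)$ is bounded by $\|\nabla g\|_{H^1L^2_\ell}\|\nabla g\|_{H^1N_\ell}\lesssim\delta D^{1/2}$. ∎

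### 5.3 Derivatives, weights and macroscopic dissipation

Let $E_1=\frac12\|\nabla g\|_{H^1L^2}^2$. Differentiating (11) and using (b) and (14), we get
$$\dot E_1+c_0D_1\le C\nu D.\tag{16}$$

The microscopic part of (14) is
$$(\partial_t+\mathcal T+L-\dot X\partial_1)h=P\mathcal Th-P^\perp\mathcal Tw+P^\perp S_1.\tag{17}$$
As in [St], we weight only the microscopic part at order zero, and the whole perturbation at higher orders. Thus let $E_2=\frac12\|h\|_\ell^2+\frac12\|\nabla g\|^2_{H^1L^2_\ell}$. By (d) and Lemma 3,
$$\dot E_2+c_0\big(\|h\|_{N_\ell}^2+\|\nabla g\|^2_{H^1N_\ell}\big)\le C\big(\|h\|_N^2+\|\nabla w\|_{H^1}^2+D_1+\nu D\big).\tag{18}$$

Next we construct an interaction functional, following [SK, St]. Let $\xi\ne0$ be a spatial frequency. Put
$$A_\xi=\sum_jA_j\xi_j/|\xi|,\qquad M=PA_\xi P,\qquad Y=P^\perp A_\xi P .$$
The distinct eigenvalues $a_i$ of $M$ on $\mathcal N$ are at distance at least $c$ from each other. Let $P_i$ be the eigenprojections, and define the skew matrix
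$$\mathsf K=\sum_{i\ne j}\frac{2P_iY^*YP_j}{a_i-a_j}.$$
Then $\operatorname{sym}(\mathsf KM)+Y^*Y=\sum_iP_iY^*YP_i$. This matrix is positive definite, because multiplication by $A_\xi$ has no eigenfunction. The bound is uniform in $\xi$ by compactness of the sphere.

Define
$$I_\xi(y)=\operatorname{Re}\langle i|\xi|Y\hat w,\hat h\rangle-\tfrac12\langle i|\xi|\mathsf K\hat w,\hat w\rangle.$$
Let $\tilde S=S_1+\dot X\partial_1y$, so that $\|\tilde S\|_{N^*}\lesssim\nu D^{1/2}$ by (a). In (14), the terms containing $\hat w$ contribute $-i|\xi|M\hat w$ to $\partial_t\hat w$ and $-i|\xi|Y\hat w$ to $\partial_t\hat h$. In $\partial_tI_\xi$, all remaining terms are paired with polynomials times $\sqrt\mu$. Young's inequality therefore gives
$$\partial_tI_\xi+c_0|\xi|^2|\hat w|^2\lesssim\langle\xi\rangle^2|\hat h|_N^2+|\widehat{\tilde S}|^2_{N^*}.$$

The same computation applies to each $\partial_jg$, with source $\partial_jS_0+\dot X\partial_1\partial_jg$. Let $E_3$ be the integral of $I_\xi(y)+\sum_jI_\xi(\partial_jg)$ over all frequencies. Then
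$$\dot E_3+c_0\|\nabla w\|_{H^1}^2\le C\big(\|h\|_N^2+D_1+\nu D\big).\tag{19}$$

### 5.4 Relative entropy

For $\mathsf M=\mu+\sqrt\mu\,m(U)$, define
$$(\eta,q_j)(U)=\int(1,A_j)\big(\mathsf M\log(\mathsf M/\mu)-\mathsf M+\mu\big)dv.$$
Then $q_j'=\eta'\mathbb F_j'$, the matrices $\eta''\mathbb F_j'$ are symmetric, and $\eta''(0)=I$.

For $\phi=\eta,\eta',\mathbb F_1$, write $\phi(U|\bar U)=\phi(U)-\phi(\bar U)-\phi'(\bar U)w$. Put
$$J=\eta'(U)-\eta'(\bar U),\qquad\tilde q_j=q_j(U)-q_j(\bar U)-\eta'(\bar U)\cdot\big(\mathbb F_j(U)-\mathbb F_j(\bar U)\big).$$
The conservation laws read
$$\partial_tw+\sum_j\partial_j\big(\mathbb F_j(U)-\mathbb F_j(\bar U)\big)+P\mathcal Th=\dot X(\bar U'+\partial_1w).$$
Multiplying by $J$ gives
$$\begin{aligned}\partial_t\eta(U|\bar U)+\operatorname{div}\tilde q={}&-\eta''(\bar U)\bar U'\cdot\mathbb F_1(U|\bar U)+\eta'(U|\bar U)\cdot\mathbb F_1'(\bar U)\bar U'\\&-J\cdot P\mathcal Th+\dot X\big(\partial_1\eta(U|\bar U)+\eta''(\bar U)\bar U'\cdot w\big).\end{aligned}$$

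We integrate against the weight $a=1+\Lambda\varepsilon\theta$, in the manner of [Go, KV]. The constant $\Lambda$ will be fixed before $\nu$, and we require $\Lambda\varepsilon\le1$. By (12) and (13), the terms contribute as follows, up to errors bounded by $C_\Lambda\nu D$.

- **Flux.** We have $\tilde q_1=\frac12A_0w\cdot w+O(\nu|w|^2)$ and $A_0w\cdot w\le-c|w^\perp|^2$. So $-\int a'\tilde q_1$ contributes at least $\frac{\Lambda c}2\|w^\perp\|_\theta^2$ to the left side.
- **Compression.** The first term on the right gives $\frac\varepsilon2\int\theta'\varphi\cdot\mathbb F_1''(0)(w,w)$. By (7), this is at most $\beta\|w_\varphi\|_\theta^2+C\|w\|_\theta\|w^\perp\|_\theta$. The second term is $O(\omega_1|w|^2)$, so it is an error.
- **Coupling.** We have $\nabla(aJ)=\nabla w+O_\Lambda(\nu|\nabla w|+\omega_0|w|)$. After integration by parts, the third term gives $(\mathcal Tw,h)$.
- **Shift.** The last term gives $-\varepsilon\dot X\tau=-2\beta\varepsilon\tau^2$.

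The unweighted energy identity for (17) has right side $-(\mathcal Tw,h)+O(\nu D)$, so the coupling terms cancel. With $E_0=\int a\,\eta(U|\bar U)\,dx+\frac12\|h\|^2$, we obtain
$$\dot E_0+(Lh,h)+\tfrac{\Lambda c}2\|w^\perp\|_\theta^2+2\beta\varepsilon\tau^2\le\beta\|w_\varphi\|_\theta^2+C\|w\|_\theta\|w^\perp\|_\theta+C_\Lambda\nu D.\tag{20}$$
Here $C$ does not depend on $\Lambda$.

### 5.5 Recovering the acoustic viscosity

The term $\beta\|w_\varphi\|_\theta^2$ has the same size as the dissipation. The unspecified constant in (19) cannot control it.

Let a circle denote the average over $\mathbb T^2$, and set
$$u=\kappa^{-1}\langle y^\circ,A\psi\rangle,\qquad E_4=\int_{\mathbb R}\langle h^\circ,\psi\rangle\,\partial_1u\,dx_1.$$
Average (14) over $\mathbb T^2$. Pairing with $A\psi$ gives $\|\partial_tu\|\lesssim D^{1/2}$. Pairing with $\psi$ gives
$$\partial_t\langle h^\circ,\psi\rangle+\kappa\,\partial_1u+\langle Lh^\circ,\psi\rangle=\langle\tilde S^\circ,\psi\rangle.$$
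Therefore
$$\dot E_4+\kappa\|\partial_1u\|^2=-\int\langle Lh^\circ,\psi\rangle\partial_1u-\int\langle\partial_1h^\circ,\psi\rangle\partial_tu+O(\nu D).$$
Now use $\langle Lh,\psi\rangle^2\le\kappa\langle Lh,h\rangle$, the inequality $st\le\frac34s^2+\frac13t^2$, and $\|\partial_1h\|_N\lesssim D_1^{1/2}+\nu D^{1/2}$. They yield
$$\dot E_4+\tfrac23\kappa\|\partial_1u\|^2\le\tfrac34(Lh,h)+C(D_1D)^{1/2}+C\nu D.\tag{21}$$

The first nonzero eigenvalue of $-\partial_\theta\,\theta(1-\theta)\,\partial_\theta$ on $(0,1)$ is $2$. As in [KV], this gives
$$\|\partial_1u\|^2=\lambda\int_0^1\theta(1-\theta)|\partial_\theta u|^2d\theta\ge2\lambda\operatorname{Var}(u),$$
where the variance is taken with respect to $\theta'dx$.

Next,
$$u-w_\varphi=(w_\varphi^\circ-w_\varphi)+\kappa^{-1}\langle(w^\perp+h)^\circ,A\psi\rangle.$$
The Poincaré inequality on $\mathbb T^2$ and the bound $\varepsilon\theta'\lesssim\varepsilon^2$ give $\|u-w_\varphi\|_\theta\lesssim\|w^\perp\|_\theta+\varepsilon D^{1/2}$. Also $\varepsilon\operatorname{Var}(w_\varphi)=\|w_\varphi\|_\theta^2-\varepsilon\tau^2$. Using (8), we conclude that
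$$\tfrac23\kappa\|\partial_1u\|^2\ge\tfrac43\beta\big(\|w_\varphi\|_\theta^2-\varepsilon\tau^2\big)-C\|w\|_\theta\|w^\perp\|_\theta-C\varepsilon D.\tag{22}$$

Add (20) and (21), and insert (22). The left side retains
$$\tfrac14(Lh,h)+\tfrac\beta3\|w_\varphi\|_\theta^2+\tfrac{\Lambda c}2\|w^\perp\|_\theta^2+\tfrac23\beta\varepsilon\tau^2.$$
Fix $\Lambda$ large enough to absorb $C\|w\|_\theta\|w^\perp\|_\theta$. Then
$$\frac d{dt}(E_0+E_4)+c_0\big(\|h\|_N^2+\|w\|_\theta^2\big)\le C(D_1D)^{1/2}+C\nu D.\tag{23}$$

### 5.6 Conclusion

Add $\kappa_3\times(19)$ and $\kappa_2\times(18)$ to (23), with fixed $0<\kappa_2\ll\kappa_3\ll1$. By Young's inequality,
$$\frac d{dt}(E_0+E_4+\kappa_3E_3+\kappa_2E_2)+c_1D\le CD_1+C\nu D$$
for some $c_1>0$. Set
$$\mathcal E=E_0+E_4+\kappa_3E_3+\kappa_2E_2+KE_1.$$
For large $K$, inequality (16) absorbs $CD_1$. Moreover,
$$|E_3|+|E_4|\lesssim\|y\|\|\nabla y\|+E_1,\qquad\|\nabla y\|\lesssim\|\nabla g\|+\varepsilon^2\|w\|,\qquad E_0\approx\|y\|^2.$$
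Fix $K$ large, and then take $\nu$ small. We obtain
$$\mathcal E\approx\|g\|^2_{H^2L^2_\ell},\qquad\dot{\mathcal E}+\tfrac{c_1}2D\le0.$$
For $\delta_0\ll\delta$ this improves the assumption $\|g\|_{H^2L^2_\ell}\le\delta$. Continuation by §5.1 gives a global solution satisfying (4), with $\int_0^\infty D\,dt<\infty$.

By (16), $E_1(t)-C\nu\int_0^tD$ is nonincreasing, so $E_1$ has a limit. Interpolation in the velocity weight gives
$$|f|_0^2\le|f|_{-1}|f|_1\lesssim|f|_N|f|_\ell .$$
Hence $E_1^2\lesssim\delta^2D$, and the limit of $E_1$ is zero. Finally, Agmon's inequality on $\Omega$ gives
$$\dot X^2\lesssim\sup_x|g|_0^2\lesssim\|g\|_{H^2L^2}\|\nabla g\|\to0.$$
This proves (ii). ∎

## 6. Nonnegativity

We first show that the flow preserves nonnegativity. Let $f$ be a solution from (ii), put $H=\sqrt\mu+f$, and assume $H(0)\ge0$. Then
$$(\partial_t+\mathcal T)H=\Gamma_0(H,H).$$
The function $\mu+\sqrt\mu f^0$ is a convex combination of two Maxwellians. Therefore
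$$0\le H^-\le\min\{|f|,|f-f^0|\}.$$
In particular, $H^-$ is bounded in $L^2_xL^2_\ell$ on bounded time intervals.

Write
$$\Gamma_0(H,H)=\Gamma_0(H^+,H^+)-\Gamma_0(H^+,H^-)-\Gamma_0(H^-,H),\qquad H^+=\sqrt\mu+f+H^-.$$
By (f), (b) and (c), at almost every $(t,x)$,
$$\begin{aligned}-\langle\Gamma_0(H,H),H^-\rangle&\le-\langle LH^-,H^-\rangle+\langle\Gamma_0(f+H^-,H^-)+\Gamma_0(H^-,f),H^-\rangle\\&\le-(c_0-C|f|_0)|H^-|_N^2+C|H^-|_0^2+C|f|_N|H^-|_0|H^-|_N\\&\le C(1+|f|_N^2)|H^-|_0^2.\end{aligned}$$
The last step uses $|f|_0\lesssim\varepsilon+\delta_0$.

Test the equation with $-\chi(x_1/R)H^-$, where $\chi$ is a smooth cutoff. To justify the chain rule, mollify in $(t,x)$. The mollified right sides converge strongly in $L^2_{\rm loc}N^*$. By (f), the negative parts of the mollified solutions converge weakly in $L^2_{\rm loc}N$.

The cutoff produces an error $O(R^{-1}\int_0^t\|H^-\|_{1/2}^2)$. Letting $R\to\infty$ gives
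$$\|H^-(t)\|^2\le C\int_0^t\big(1+\sup_x|f|_N^2\big)\|H^-\|^2\,dt'.$$
The coefficient is locally integrable in time. By Gronwall's lemma, $H^-=0$.

Now follow the idea of Liu–Yu [LY] and take $f_{\rm in}=f^0$. The corresponding density is positive. By (3),
$$\|f^0-\bar f\|_{H^2L^2_\ell}\lesssim\varepsilon^{3/2},$$
which is less than $\delta_0$ for small $\varepsilon$. The solution stays nonnegative. By (ii), its translates converge to $\bar f$ in $L^\infty_xL^2_v$. Hence $\mu+\sqrt\mu\bar f\ge0$. This proves (iii). ∎
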